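\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\eps{{\varepsilon}}
\def\T{{\mathcal T}}
\def\Y{{\mathcal Y}}
\def\N{{\mathcal N}}
\def\OPT{{\mathrm{OPT}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}

\begin{document}

\begin{titlepage}
\title{Optimal-Size Nets and Constant-Factor Hitting Sets and Covers\\ for Fat Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the size of $p$-nets for fat triangles in the plane, that is, triangles whose angles are bounded below by a positive constant. Every finite point set has a $p$-net of size $O(\alpha(1/p)/p)$ for these ranges, where $\alpha$ is the inverse Ackermann function, and this bound is tight. The previous bound, due to Aronov, Ezra and Sharir~\cite{AES}, was $O(\log\log(1/p)/p)$. For the dual range space, in which the net consists of triangles, the tight bound is $\Theta(\log\alpha(1/p)/p)$. Both lower bounds hold for equilateral triangles, and they apply to relative $(p,\eps)$-approximations as well.

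The lower bounds show that the standard linear programs for hitting set and set cover with fat triangles have unbounded integrality gaps. We nevertheless give deterministic polynomial-time \emph{constant-factor} approximation algorithms for both problems, in their unweighted versions. The best published factors were $O(\log\log\OPT)$ and $O(\log\log^*\OPT)$, respectively. Neither problem has a polynomial-time approximation scheme unless $\mathrm{P}=\mathrm{NP}$.
\end{abstract}
\end{titlepage}

\section{Introduction}

A finite \emph{range space} consists of a finite set $X$ and a family of subsets of $X$, called ranges. For $0<p<1$, a \emph{$p$-net} is a subset of $X$ that meets every range with at least $p|X|$ elements. A \emph{relative $(p,\eps)$-approximation} is a sample, possibly weighted, that estimates the size of each such range within a factor $1\pm\eps$, and the size of each smaller range within an additive error $\eps p|X|$. For $\eps<1$ it is in particular a $p$-net.

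A finite set $X$ of points and a finite family $\T$ of regions define two range spaces. In the \emph{primal} one, the ground set is $X$ and the ranges are the sets $T\cap X$ for $T\in\T$. In the \emph{dual} one, the ground set is $\T$ and a range consists of the regions containing a given point. They also define two optimization problems. \emph{Hitting set} asks for a smallest subset of $X$ meeting every region, and \emph{set cover} asks for a smallest subfamily of $\T$ covering $X$. We write $\OPT$ for the size of an optimal solution. Efficiently computable nets of size $g(1/p)/p$, for a slowly growing $g$, give an $O(g(\OPT))$-approximation algorithm~\cite{BG,ERS}. Primal nets serve for hitting set and dual nets for set cover.

We study these questions for \emph{$\gamma$-fat triangles}, whose angles are all at least a fixed constant $\gamma>0$.

\paragraph{Previous results.}
Range spaces of bounded VC-dimension have $p$-nets of size $O(\log(1/p)/p)$~\cite{HW}. The logarithm can be removed for disks and for halfspaces in three dimensions~\cite{MSW}. It cannot be removed for halfspaces in four dimensions~\cite{PT} or for lines in the plane~\cite{HoS}.

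Aronov, Ezra and Sharir~\cite{AES} obtained primal nets of size $O(\log\log(1/p)/p)$ for axis-parallel rectangles, for axis-parallel boxes in three dimensions, and for fat triangles. Pach and Tardos~\cite{PT} proved a matching lower bound for rectangles. Ezra~\cite{Ezra} showed that, for constant $\eps$, the same size suffices for weighted relative approximations in all three cases. She derived this from a general theorem on \emph{well-behaved} range spaces, in which any $n$ elements induce $O(n\phi(n)k^{c})$ ranges of size at most $k$, for a slowly growing function $\phi$ and a constant $c$. The doubly logarithmic bound is described in~\cite{Ezra} as optimal for all three families, but the lower bound of~\cite{PT} does not apply to fat triangles.

For the dual range space of fat triangles, Clarkson and Varadarajan~\cite{CV} obtained nets of size $O(\log\log(1/p)/p)$, using the bound of Matou\v{s}ek et al.~\cite{MPSSW} on the complexity of their union. This was reduced to $O(\log\log\log(1/p)/p)$ in~\cite{AES,Var}, and to $O(\log\log^*(1/p)/p)$ through the work of Aronov et al.~\cite{ABES}. We are not aware of a published superlinear lower bound for fat triangles in either range space.

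These nets give approximation factors $O(\log\log\OPT)$ for hitting set and $O(\log\log^*\OPT)$ for set cover. On the negative side, neither problem has a polynomial-time approximation scheme unless $\mathrm{P}=\mathrm{NP}$~\cite{HQ}; see also~\cite{CG}.

\paragraph{Our results.}
We show that the worst-case size of $p$-nets for fat triangles is
\[
\Theta\left(\frac{\alpha(1/p)}{p}\right)\ \text{in the primal range space,}\qquad
\Theta\left(\frac{\log\alpha(1/p)}{p}\right)\ \text{in the dual one}
\]
(Theorem~\ref{thm:nets}). Thus fat triangles have much smaller nets than rectangles, but they do not have nets of linear size. In particular, no algorithm whose output is bounded in terms of the standard linear program can achieve a constant factor. Our second result is that a constant factor can still be achieved in deterministic polynomial time, both for set cover (Theorem~\ref{thm:cover}) and for hitting set (Theorem~\ref{thm:hit}).

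All the upper bounds start from one reduction. We sort the points in the depth-first order of a quadtree, in each of a constant number of skew coordinate systems. A fat triangle then becomes the union of $O(1)$ \emph{shadows}, where a shadow is the part of an interval of one of these orders that lies below a line. For any two disjoint intervals, two points suffice to hit all the relevant halfplanes that meet both. This turns the construction of a primal net into a problem about intervals alone.

The algorithms use the fact that the integrality gap comes from very small parts of an instance. At the loss of a constant factor, we split the instance into independent subproblems of fractional optimum $O(\log\log n)$. A subproblem may still contain many candidate points or triangles. We select $(\log\log n)^{O(1)}$ of them and examine all subsets of the selection.

Several ingredients come from earlier work. Canonical directions and quadtrees were applied to fat objects in~\cite{MPSSW,ABES}, and Lemma~\ref{lem:sep} expresses the ABA-free property studied in~\cite{KP}. The interval problem was solved by Alon et al.~\cite{AKNSS}, who used it to construct weak nets for points in convex position. Our lower bounds adapt the double induction of Hart and Sharir~\cite{HS}, and its realization by segments due to Wiernik and Sharir~\cite{WS} and to Shor (see~\cite{SA}). We insert independent switches into this construction, which allows a union bound like that of~\cite{PT}. The recursion in Lemma~\ref{lem:sum} follows~\cite{HS}, and Lemma~\ref{lem:transfer} is close in spirit to guard-quadtrees~\cite{BHTT}. Exhaustive search on very small pieces goes back at least to Lipton and Tarjan~\cite{LT}.

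\section{The Construction of the Nets}

\subsection{Preliminaries}

We fix $\gamma>0$, and ``fat'' means $\gamma$-fat. Implicit constants depend only on $\gamma$. Triangles and halfplanes are closed. We fix $\theta=\theta(\gamma)\in(0,1/2)$ such that a fat triangle of diameter $D$ has inradius at least $\theta D$.

Put $A_1(x)=2x$ and $A_{k+1}(x)=A_k^{(x)}(1)$, where the superscript denotes iteration, and let $\alpha(x)=\min\{k: A_k(3)\ge x\}$. We have $A_k(3)\ge 2^k$, and $A_{k+1}(3)=A_{k-1}(A_k(3))$ for $k\ge2$.

\paragraph{Sweeps and shadows.}
A \emph{sweep} of a finite planar set $Y$ consists of affine coordinates $(\xi,\eta)$ and a linear order $\prec$ on $Y$ such that $x\preceq y$ whenever $\xi(x)\le\xi(y)$ and $\eta(x)\le\eta(y)$. Intervals, prefixes and suffixes refer to this order. A \emph{lower halfplane} is a set $\{\eta\le\sigma\xi+\tau\}$ with slope $\sigma>0$. A \emph{shadow} of $Y$ is a set $I\cap h$, where $I$ is an interval of $Y$ and $h$ is a lower halfplane. It is \emph{anchored} if $I$ is a prefix or a suffix of $Y$.

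\begin{lemma}\label{lem:sep}
Let $h\ne h'$ be lower halfplanes with slopes $\sigma\le\sigma'$. If $x,y\in Y$ satisfy $x\in h\setminus\inter h'$ and $y\in h'\setminus\inter h$, then $x\preceq y$.
\end{lemma}
\begin{proof}
Neither halfplane lies in the interior of the other, so $\sigma<\sigma'$. Move the origin to the crossing point of the two lines. At $x$ we have $\sigma'\xi\le\eta\le\sigma\xi$, which forces $\xi,\eta\le0$. At $y$ we have $\sigma\xi\le\eta\le\sigma'\xi$, which forces $\xi,\eta\ge0$.
\end{proof}

\begin{lemma}\label{lem:bridge}
Let $A,B\subseteq Y$ be nonempty, with all of $A$ preceding all of $B$. There are vertices $a$ of $\conv A$ and $b$ of $\conv B$ such that every lower halfplane meeting both $A$ and $B$ contains $a$ or $b$.
\end{lemma}
\begin{proof}
Put $f_A(\sigma)=\min_A(\eta-\sigma\xi)$, and define $f_B$ in the same way. Suppose first that $f_A(\sigma_0)=f_B(\sigma_0)$ for some $\sigma_0>0$. Then there is a lower halfplane $h_0$ of slope $\sigma_0$ whose interior avoids $A\cup B$ and whose boundary contains vertices $a$ and $b$ of the two hulls. Let $h\ne h_0$ contain $a'\in A$ and $b'\in B$. If its slope is at least $\sigma_0$, then $b\in h$, since otherwise Lemma~\ref{lem:sep} gives $b\preceq a'$. If its slope is smaller, then $a\in h$, since otherwise $b'\preceq a$.

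In the remaining cases $f_A-f_B$ has constant sign on $(0,\infty)$. Suppose $f_B<f_A$. Letting $\sigma\to0$, we see that a lowest vertex $b$ of $\conv B$ has $\eta(b)\le\eta(a')$ for all $a'\in A$. As $a'\prec b$, this forces $\xi(b)>\xi(a')$. So every lower halfplane meeting $A$ contains $b$. If $f_A<f_B$, we let $\sigma\to\infty$ and find in the same way that every lower halfplane meeting $B$ contains a fixed rightmost vertex of $\conv A$.
\end{proof}

We call $\{a,b\}$ the \emph{bridge} of $A$ and $B$.

\begin{lemma}\label{lem:anchored}
Fix a sweep of $Y$. The following subsets of $Y$ can be found in polynomial time.

\emph{(a)} Given a partition of $Y$ into $m$ intervals, a set of $O(m\log 2m)$ points that hits every shadow meeting at least five of the intervals.

\emph{(b)} Given nonnegative weights $w$ on $Y$ and $q>0$, a set of $O(w(Y)/q)$ points that hits every anchored shadow of weight at least $q$.
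\end{lemma}
\begin{proof}
For a partition into intervals $Y_1,\dots,Y_m$, take the bridge of $Y_1\cup\dots\cup Y_{j-1}$ and $Y_j$ for every $j\ge2$. Suppose that $I$ is a prefix and $I\cap h$ meets three of the intervals, the middle one being $Y_j$. Then $I$ contains $Y_1\cup\dots\cup Y_j$, and $h$ contains a point of the bridge with index $j$. Treating suffixes symmetrically, we obtain at most $4m$ points that hit every anchored shadow meeting three intervals.

For (a), split the list of intervals into two halves, apply this construction to each half, and recurse in each half. A shadow whose interval lies in neither half is the union of two anchored shadows, one of each half. If it meets five intervals, then one of the two meets three.

For (b) we may assume $w(Y)\ge q$. Partition $Y$ into $O(w(Y)/q)$ intervals, each a singleton or of weight less than $q/2$. Take the singletons and the bridges above. A shadow of weight at least $q$ that avoids the singletons meets at least three intervals.
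\end{proof}

\paragraph{Frames.}
Let $X$ be a finite point set. A \emph{frame} is an affine coordinate system whose positive quadrant contains $X$. Its \emph{boxes} are the sets $[i2^l,(i+1)2^l)\times[j2^l,(j+1)2^l)$ in these coordinates, for integers $i,j,l$. Distances and diameters are always Euclidean. For each $r>0$, the boxes with diameter in $(r/2,r]$ tile the plane. For a frame with fixed axes, a set of diameter $O(r)$ meets $O(1)$ of them.

Order the four half-open quadrants, and the four children of every box, as lower left, lower right, upper left, upper right. This defines a linear order $\prec$ on the plane, known as the Z-order. It restricts to a sweep of every subset of $X$, and every box is an interval of it.

Let $h\ne h'$ be lower halfplan�es of a frame and let $z$ be a point. We say that $h$ is \emph{above} $h'$ \emph{at} $z$ in each of three cases: $h$ has the larger slope and the lines cross at a point $\preceq z$; $h$ has the smaller slope and they cross at a point $\succ z$; or they are parallel and $h\supset h'$.

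\begin{lemma}\label{lem:above}
For each $z$ this relation is a linear order. If $h$ is above $h'$ at $z$, then $h'\setminus h$ lies entirely before $z$ or entirely after $z$. In particular, $z\notin h'\setminus h$.
\end{lemma}
\begin{proof}
The upper envelope of finitely many lines of positive slope is an increasing curve, so its vertices appear in the order $\prec$. Take its edge with left endpoint $\preceq z$ and right endpoint $\succ z$, where a missing endpoint imposes no condition. A line of smaller slope crosses the line of this edge at or before the left endpoint. A line of larger slope crosses it at or after the right endpoint. Hence every finite family has a member above all the others at $z$. Since exactly one of any two halfplanes is above the other, the relation is a linear order.

By the proof of Lemma~\ref{lem:sep}, the set $h'\setminus h$ strictly precedes the crossing point if $h$ has the larger slope, and strictly follows it if $h$ has the smaller slope. In the parallel case it is empty.
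\end{proof}

\begin{lemma}\label{lem:decomp}
There is a set $\Phi$ of $O(1)$ frames, whose axis directions depend only on $\gamma$, with the following property. Let $T$ be a fat triangle of diameter $D$, let $x\in T$, and let $0<r\le\theta D/2$. Then $x$ lies in a box $Q$ of a frame in $\Phi$ such that $r/2<\diam Q\le r$ and $T\cap Q\cap X$ is the union of two anchored shadows of $Q\cap X$.

In particular, $T\cap X$ is the union of $O(1)$ shadows of $X$ in frames of $\Phi$.
\end{lemma}
\begin{proof}
Choose $O(1)$ pairs $(u,v)$ of linearly independent unit vectors, so that every unit vector is within distance $\theta/4$ of both members of some pair. Each pair gives a frame in which $(\xi,\eta)$ denotes the point $\xi u-\eta v$, measured from a suitable origin.

Let $o$ be the incenter of $T$. If the line of an edge is within distance $r$ of $x$, its inner unit normal $\nu$ satisfies $\nu\cdot(o-x)\ge\theta D-r\ge\theta|o-x|/2$. Take a pair $(u,v)$ close to the direction of $o-x$, or any pair if $x=o$. Then $\nu\cdot u>0$ and $\nu\cdot v>0$ for each such edge, so its inner halfplane is a lower halfplane of this frame. There are at most two such edges, because the three normals have a vanishing positive combination.

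Let $Q$ be the box of the stated size that contains $x$. The other edge lines miss $Q$, so $T\cap Q=h\cap h'\cap Q$ for lower halfplanes $h,h'$ with slopes $\sigma\le\sigma'$. (If there are fewer than two such edges, use halfplanes containing $Q$.) By Lemma~\ref{lem:sep}, we can split $Q\cap X$ into a prefix $I$ that avoids $h'\setminus h$ and a suffix $I'$ that avoids $h\setminus h'$. Then $T\cap Q\cap X=(I\cap h')\cup(I'\cap h)$.

For the last assertion take $r=\theta D/2$. Only $O(1)$ boxes of this size meet $T$.
\end{proof}

\subsection{The Upper Bounds}

\paragraph{The primal range space.}
A \emph{$t$-chain} is a sequence of $t$ consecutive, disjoint, nonempty intervals of integers. A triple of integers \emph{stabs} the chain if its members lie in three different intervals. Alon et al.~\cite{AKNSS} show that, for $k\ge3$, all $2k$-chains in $\{1,\dots,m\}$ can be stabbed by $O(m\,\alpha_k(m))$ triples, where $\alpha_k(m)=\min\{x:A_k(x)\ge m\}$ and the implicit constant is absolute. So $O(m)$ triples suffice when $m\le A_k(3)$.

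Let $n=|X|$, and let $c$ bound the number of shadows per triangle in Lemma~\ref{lem:decomp}. Choose $k=\alpha(1/p)+O(1)$, with $k\ge3$, so that $t=2k+1$ satisfies $3ct/p\le A_k(3)$. If $n<ct/p$, we take all of $X$ as the net. Otherwise, in each frame of $\Phi$, we partition $X$ into $m\le3ct/p$ intervals $X_1,\dots,X_m$ with at most $pn/(ct)$ points each. Take $O(m)$ triples stabbing all $2k$-chains. For each triple $g_1<g_2<g_3$, put into the net the bridge of
\[
A=X_{g_1+1}\cup\dots\cup X_{g_2}\qquad\text{and}\qquad B=X_{g_2+1}\cup\dots\cup X_{g_3}.
\]
In total we choose $O(t/p)=O(\alpha(1/p)/p)$ points.

A fat triangle with at least $pn$ points contains a shadow $I\cap h$ with at least $pn/c$ points. This shadow meets $t$ of the intervals of its frame, say those with indices $b_1<\dots<b_t$. The integer intervals $[b_j,b_{j+1}-1]$, for $1\le j<t$, form a $2k$-chain. For a triple that stabs it, each of $A$ and $B$ contains some $X_{b_j}$ and therefore meets $h$. Also $b_1\le g_1$ and $g_3<b_t$, so $A\cup B\subseteq I$. Hence $I\cap h$ contains a point of the bridge.

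\paragraph{The dual range space.}
Given $n$ fat triangles, let $X$ contain one point for each distinct range. Decompose the triangles by Lemma~\ref{lem:decomp}. A point in $pn$ triangles lies in $\Omega(pn)$ shadows of a single frame, out of $O(n)$ shadows in total. So it suffices to find a net for the shadows of each frame.

Let $z_1\prec z_2\prec\cdots$ be the points of $X$. For each shadow $I\cap h$, draw the polygonal curve whose height at abscissa $j$ is the rank of $h$, from the bottom, at $z_j$. Ties between equal halfplanes are broken in a fixed way. Any two curves cross at most once. By Lemma~\ref{lem:above}, we can place a point at abscissa $j$ below exactly the curves whose halfplanes contain $z_j$. Now restrict each curve to a small neighborhood of the abscissa range of its interval $I$.

The upper envelope of any $r$ of the resulting arcs has $O(r\alpha(r))$ pieces~\cite{HS}. By the Clarkson--Shor bound~\cite{CS}, the regions below them induce $O(r\alpha(r)k^2)$ dual ranges of size at most $k$. Thus this range space is well behaved with $\phi=\alpha$. A well-behaved range space with nondecreasing $\phi$ has $p$-nets of size $O\bigl(\frac1p\log(1+\phi(O(1/p)))\bigr)$~\cite{CGKS,MDG}. This gives the bound $O(\log\alpha(1/p)/p)$ for small $p$.

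\subsection{The Lower Bounds}

A \emph{network} has $n$ wires that run through $i$ layers. In each layer the wires are paired into \emph{switches}, and each switch has a designated \emph{first input}. The switches of a layer are partitioned into \emph{gates} of $M$ switches each, so there are $in/(2M)$ gates in all.

A \emph{setting} declares each switch straight or crossed. It thereby determines $n$ paths, one from each input of the network. A path is \emph{selected} at a gate if it enters a crossed switch of that gate through the first input.

\begin{lemma}\label{lem:network}
For all $i\ge1$ and $M\ge2$ there is a network with $i$ layers, gates of $M$ switches, and $n\le A_{2i}(2M)$ wires, with the following property. For every setting, one can assign a point to each gate and an equilateral triangle to each path, so that a triangle contains a point if and only if its path is selected at the corresponding gate.
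\end{lemma}

The proof is in Appendix~\ref{app:network}. Note that $\alpha(n)=O(i+\log M)$. For both lower bounds we cross each switch independently with probability $1/2$.

\paragraph{The primal range space.}
Let $i\ge8$ and $M=4i(i+1)2^i$. The number of gates is $v=n2^{-i}/(8(i+1))$. Fix a set $H$ of at most $v/2$ gates.

Consider the auxiliary setting that crosses exactly the switches in the gates outside $H$. Its paths are selected at least $Mv/2=in/4$ times in total, and never in $H$. Each path is selected at most $i$ times, so at least $n/8$ paths are selected at least $i/8$ times. A path shares switches with at most $i$ others. We can therefore choose $n/(8(i+1))$ of these paths with no two sharing a switch.

The random setting agrees with the auxiliary one along each chosen path with probability $2^{-i}$, and these events are independent. So it agrees along none of them with probability at most $e^{-v}$. There are at most $2^v$ choices of $H$. Hence, in some setting, every $H$ misses all the selections of some path that is selected at least $i/8$ times. Lemma~\ref{lem:network} now gives $v$ points, more than $v/2$ of which are needed to hit the equilateral triangles containing at least $i/8$ of them.

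For small $p$, choose $i=\Theta(\alpha(1/p))$ so that $n\le1/p$. Take $\lfloor i/(8pv)\rfloor$ far-apart copies of the point set. Together they have at most $i/(8p)$ points, so a $p$-net must hit all the triangles just described. It therefore has at least $i/(32p)$ points.

\paragraph{The dual range space.}
Let $M\ge2$ and $i=4M2^M$. Fix a set $H$ of at most $n/8$ inputs of the network, and call a path \emph{free} if it starts outside $H$. Reveal the setting layer by layer.

Whatever happened in earlier layers, at most $n/8$ of the $n/2$ first inputs in a layer carry paths that are not free. So in at least $n/(4M)$ gates of the layer, at least $M/2$ first inputs carry free paths. In each such gate, independently with probability $2^{-M}$, exactly these free paths are selected. The probability that this never happens is at most $\exp(-in2^{-M}/(4M))=e^{-n}$.

There are at most $2^n$ choices of $H$. So Lemma~\ref{lem:network} gives $n$ equilateral triangles, more than $n/8$ of which are needed to cover the points lying in at least $M/2$ of them. Choose $M=\Theta(\log\alpha(1/p))$ so that $n\le1/p$, and take $\lfloor M/(2pn)\rfloor$ far-apart copies. Every $p$-net then has at least $M/(32p)$ triangles.

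Together with the upper bounds, this proves:

\begin{theorem}\label{thm:nets}
Fix $0<\gamma\le\pi/3$. As $p\to0$, the worst-case size of a smallest $p$-net is $\Theta(\alpha(1/p)/p)$ for the primal range space of points and $\gamma$-fat triangles, and $\Theta(\log\alpha(1/p)/p)$ for the dual range space. The lower bounds hold for equilateral triangles.
\end{theorem}

\noindent{\bf Remarks:}
{\bf 1).} The support of a weighted relative $(p,\eps)$-approximation with $\eps<1$ is a $p$-net, so the lower bounds apply to it too.

\noindent{\bf 2).} Keep only the triangles with at least $i/8$ points in the first construction, and only the points in at least $M/2$ triangles in the second. The uniform weights $8/i$ and $2/M$ are then fractional solutions. So the standard linear programs for hitting set and set cover have integrality gaps $\Omega(\alpha(n))$ and $\Omega(\log\alpha(n))$, respectively.

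\section{The Approximation Algorithms}

The input is now a finite point set $X$ and a finite family $\T$ of fat triangles, with rational coordinates. We put $n=|X|+|\T|$ and assume that the instance is feasible. All frames and auxiliary directions can be chosen rational.

\subsection{Passing Between Frames}

We need to compare partitions of $X$ that come from different frames. Let $S\subseteq X$, and let $K\ge8$ be a constant. A box $Q$ is \emph{$K$-marked} if there are distinct $s,s'\in S$ with
\[
|s-s'|/K\le\diam Q\le K|s-s'|\qquad\text{and}\qquad\dist(Q,s)\le K|s-s'|.
\]
In each frame we also mark one box containing $X$.

A frame has $O(|S|)$ marked boxes. Indeed, a well-separated pair decomposition~\cite{CK} covers all pairs of distinct points of $S$ by $O(|S|)$ products $A\times B$ with $\diam A,\diam B\le\dist(A,B)$. The pairs in one product mark only $O(1)$ boxes.

Two points of $X$ belong to the same \emph{cell} of a frame if they lie in the same marked boxes of that frame. Cutting the order of the frame at both ends of each marked box partitions $X$ into $O(|S|)$ intervals, which we call \emph{slabs}. Each slab is contained in a cell.

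\begin{lemma}\label{lem:transfer}
Partition $X$ into intervals $X_1,\dots,X_m$ of a frame $F$, and let $S$ consist of their first points. Then each cell of a frame $F'$ meets $O(1)$ of the sets $X_j$. The constant depends only on the axes of $F$ and $F'$.
\end{lemma}
\begin{proof}
Let $R$ be a cell, and let $\Delta$ be the diameter of the smallest marked box of $F'$ containing it. Cover $R$ by $O(1)$ boxes of $F$ that meet $R$ and have diameter at most $\Delta$. Let $U$ be their union and put $S'=S\cap U$, so that $\diam S'\le3\Delta$. The set $U\cap X$ consists of $O(1)$ intervals of $F$, and an interval containing no point of $S$ lies in a single $X_j$. This proves the lemma when $|S'|\le1$.

Otherwise choose $s,s'\in S'$ at distance $\delta=\diam S'$. No point $x\in R$ is within distance $2\delta$ of $s$. If it were, the box of $F'$ containing $x$ with diameter in $(\delta/8,\delta/4]$ would be marked. That box would then contain $R$, although its diameter is less than $\Delta$.

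Cover $S'$ by $O(1)$ boxes of $F$ that meet $S'$ and have diameter at most $\delta$. These boxes avoid $R$. Removing them from $U\cap X$ leaves $O(1)$ intervals of $F$ that cover $R$ and contain no point of $S$.
\end{proof}

\subsection{Set Cover}

For $Z\subseteq X$, let $\kappa(Z)$ be the least number of input triangles covering $Z$, and let $\kappa^*(Z)$ be the value of the linear programming relaxation. Since the VC-dimension is bounded, $\kappa^*\le\kappa=O(\kappa^*\log 2\kappa^*)$ for nonempty sets~\cite{HW,ERS}. We first bound the cost of covering the intervals of a partition separately.

\begin{lemma}\label{lem:sum}
There is a constant $C$ with the following property. Let $\kappa(Z)=k$, and partition $Z$ into intervals $Z_1,\dots,Z_m$ of a frame in $\Phi$. Then
\[
\sum_{j=1}^m\kappa(Z_j)\le C\min\{\,k^2+m,\ \ k+m\log 2m\,\}.
\]
\end{lemma}
\begin{proof}
Decompose an optimal cover of $Z$ into $O(k)$ shadows. Apply Lemma~\ref{lem:transfer} to $Z$, with $K=8$. Every frame of $\Phi$ then has $O(m)$ slabs, each meeting $O(1)$ of the sets $Z_j$. It therefore suffices to prove the following statement about a single frame. Given $k$ shadows and $m$ slabs, we can choose for each slab some of the shadows that together cover the part of the union of all $k$ shadows in that slab, with the total number of choices bounded as in the lemma.

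For the first bound, cut the order at the ends of the slabs, at the ends of the intervals of the shadows, and at the crossing points of their lines. There are $O(k^2+m)$ pieces. The order of Lemma~\ref{lem:above} is constant on each piece. So the topmost shadow among those whose intervals contain the piece suffices there.

For the second bound, consider first $r$ shadows whose intervals are prefixes of one set $Y$. We claim that $Y$ can be cut into at most $2r+1$ intervals, in each of which at most one shadow is needed. Insert the shadows in order of increasing slope, and let $I'\cap h'$ be the new one. If it covers no new point, do nothing. Otherwise let $z$ be the first new point that it covers. Suppose that $y\in I'$, with $y\succ z$, lies in an old shadow $I\cap h$. Since $I$ is a prefix, $z\in I$, and so $z\in h'\setminus h$. Lemma~\ref{lem:sep} then implies $y\in h'$. Thus the new shadow suffices from $z$ to the end of $I'$, and it is not needed elsewhere. The number of intervals grows by at most two, which proves the claim. Suffixes are symmetric.

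Now split the list of slabs into two halves. Suppose that $k_0$ shadows have intervals meeting both halves. Each of them is anchored in both halves, so by the claim their union is handled with $O(k_0+m)$ choices. Handle the remaining shadows recursively, each in its own half. When only one slab is left, choose all the shadows that have reached it. The total is $O(k+m\log 2m)$.
\end{proof}

\paragraph{Splitting the instance.}
Let $L\ge4C$. An \emph{$L$-partition} of $Z$ in a frame is obtained by scanning $Z$ in order and closing an interval as soon as its value of $\kappa^*$ reaches $L$. Each part has $\kappa^*\le L+1$, and each part except the last has $\kappa\ge L$. If there are $m\ge2$ parts and $k=\kappa(Z)$, then
\begin{equation}\label{eq:parts}
2Cm\le mL/2\le\sum_j\kappa(Z_j)\le C(k^2+m).
\end{equation}
So an $L$-partition always has at most $k^2$ parts.

Take $L=C'\log(2+\kappa^*(Z))$, with $C'$ a sufficiently large constant. Since $m\le k^2$, we then have $C\log 2m\le L/4$. For $m\ge2$, the second bound of Lemma~\ref{lem:sum} and~\eqref{eq:parts} give
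\[
\sum_j\kappa(Z_j)\le Ck+mL/4\le Ck+\frac12\sum_j\kappa(Z_j).
\]
Hence $\sum_j\kappa(Z_j)=O(k)$, which is also true when $m=1$.

We apply this step to $X$, and then once more to each part. This partitions $X$ into sets $Z$ with $\kappa^*(Z)=O(\log\log n)$ and $\sum_Z\kappa(Z)=O(\OPT)$.

\paragraph{Solving a small instance.}
Fix such a set $Z$ and put $k=\kappa(Z)$. We construct a family of $O(k^6)$ \emph{candidate} triangles that contains a cover of $Z$ of size $O(k)$.

Decompose all input triangles into shadows of $Z$. In each frame of $\Phi$, compute a $4C$-partition $Z_1,\dots,Z_m$, where $m\le k^2$, and choose points $z_j\in Z_j$. Each $Z_j$ has a cover of constant size. We find one by exhaustive search and make its triangles candidates. Next, for all $a\le j\le b$, consider the shadows of this frame whose intervals contain $Z_a\cup\dots\cup Z_b$. If there are any, take one whose halfplane $h_{a,j,b}$ is topmost at $z_j$, and make its triangle a candidate.

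Let $I\cap h$ be a shadow of an input triangle. We show that $O(1)$ candidates cover it. At most two parts meet $I$ without being contained in it, and we use their stored covers. Let $Z_a,\dots,Z_b$ be the parts contained in $I$, if there are any. By Lemma~\ref{lem:above}, every index $j\in[a,b]$ is of at least one of two types:
\begin{itemize}
\item \emph{left}: $h_{a,j,b}$ contains every point of $h$ that is $\preceq z_j$;
\item \emph{right}: $h_{a,j,b}$ contains every point of $h$ that is $\succeq z_j$.
\end{itemize}
If $a$ is right, its candidate and the cover of $Z_a$ finish the task. The case where $b$ is left is symmetric. Otherwise there is a left index $j$ such that $j+1$ is right. Their two candidates, together with the covers of $Z_j$ and $Z_{j+1}$, cover $h\cap(Z_a\cup\dots\cup Z_b)$.

Applying this to the $O(k)$ shadows of an optimal cover, we see that $O(k)$ candidates cover $Z$. We find a smallest cover by candidates by trying all $2^{O(k^6)}=n^{o(1)}$ subfamilies. We conclude:

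\begin{theorem}\label{thm:cover}
For every fixed $\gamma>0$, set cover for points and $\gamma$-fat triangles has a deterministic polynomial-time $O(1)$-approximation algorithm.
\end{theorem}

\subsection{Hitting Set}

We first separate the triangles into three classes by the standard shifting argument~\cite{Chan}. Scale the input to have diameter at most $1/6$. Take three orthonormal frames whose origins are successively shifted by $(1/3,1/3)$. For a triangle of diameter $D$, choose $l\ge0$ with $3D<2^{-l}\le6D$. Parallel lines of the three grids of side $2^{-l}$ are at least $2^{-l}/3$ apart. So the triangle meets at most one vertical and one horizontal line, and it lies in a box of one of the three grids.

We solve the three classes separately. Thus we may assume that there is a frame $F_0$ in which every input triangle $T$ is contained in a box of diameter at most $9\diam T$.

The next proposition says that a triangle is either confined to one cell or has a simple description. Its proof is in Appendix~\ref{app:structure}.

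\begin{proposition}\label{prop:structure}
Given a partition of $X$ into $m$ intervals of $F_0$, one can compute in polynomial time
\begin{itemize}
\item a partition of $X$ into cells, each meeting at most $c_1=O(1)$ of the given intervals;
\item for each frame in $\Phi$, a partition of $X$ into $O(m)$ intervals, called slabs;
\item a family $\Y$ of subsets of $X$, each equipped with a sweep, that includes all the slabs and covers each point of $X$ only $O(1)$ times.
\end{itemize}
For each input triangle $T$ such that $T\cap X$ is not contained in a cell, one can also write $T\cap X$ as a union of $O(1)$ pieces, each of one of the following types:

\emph{(i)} an anchored shadow of a member of $\Y$;

\emph{(ii)} a shadow of $X$, in a frame of $\Phi$, whose interval is a union of slabs of that frame.
\end{proposition}

Applying Lemma~\ref{lem:anchored}(b) to every member of $\Y$ gives the following rounding rule.
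\begin{quote}
$(*)$ For any nonnegative weights $w$ on $X$ and any constant $q>0$, one can find $O(w(X))$ points that hit all anchored shadows of members of $\Y$ with weight at least $q$.
\end{quote}

\paragraph{Splitting the instance.}
Solve the linear program, obtaining weights $w$ with $w(X)\le\OPT$ and $w(T\cap X)\ge1$ for all $T\in\T$. Put $\beta=1/(2c_1)$. Add to the solution the $O(\OPT)$ points of weight at least $\beta$, and delete these points and the triangles they hit.

Consider an instance that still has a triangle, and let $W\ge1$ be its total weight. Put $L=\log_2(2+W)$. Partition its points into $m=O(1+W/L)$ intervals of $F_0$, each of weight at most $2L$, and apply Proposition~\ref{prop:structure}. In each frame of $\Phi$, apply Lemma~\ref{lem:anchored}(a) to the slabs and add the resulting $O(m\log 2m)=O(W)$ points to the solution.

Suppose that $T$ has not been hit and is not confined to a cell. Each of its pieces of type (ii) then meets at most four slabs, so it is a union of at most four pieces of type (i). Thus $T$ contains a piece of type (i) with weight $\Omega(1)$. By $(*)$, another $O(W)$ points hit all such triangles.

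The remaining triangles form independent instances, at most one in each cell, each of total weight $O(L)$. We apply this step to the original instance, and then once more to each resulting instance. Altogether we add $O(\OPT)$ points. We are left with instances of weight $O(\log\log n)$ on pairwise disjoint point sets. Their optima add up to at most $\OPT$.

\paragraph{Solving a small instance.}
Fix one of these instances, and let $H$ be an optimal hitting set for it. Partition its points into $m=O(\log\log n)$ intervals of $F_0$, each of weight less than $2\beta$, and apply Proposition~\ref{prop:structure}. Now every cell has weight less than $1$. So no triangle is confined to a cell, and all triangles are decomposed into pieces.

Take the bridge of every pair of slabs belonging to the same frame. For a slab $J$, let $N_J$ be the set of points chosen from $J$ in its bridges. They are vertices of $\conv J$. Let $N$ be the union of all the sets $N_J$, so that $|N|=O(m^2)$.

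Let $I\cap h$ be a piece of type (ii). Call a slab $J\subseteq I$ of its frame \emph{exceptional} for this piece if $h$ meets $J$ but not $N_J$. By Lemma~\ref{lem:bridge}, a piece has at most one exceptional slab. For a triangle $T$, let $T^\circ$ be the union of its pieces of type (i) and of the sets $J\cap h$ arising from exceptional slabs of its other pieces. Then $T^\circ\subseteq T$, and $T^\circ$ is a union of $O(1)$ pieces of type (i).

\begin{lemma}\label{lem:guess}
There is a set $N'\subseteq N$ of size $O(|H|)$ such that, for every triangle $T$ of the instance, $N'$ meets $T$ or $H$ meets $T^\circ$.
\end{lemma}
\begin{proof}
For each $x\in H$ and each frame of $\Phi$, let $J$ be the slab containing $x$. Choose at most three vertices of $\conv J$ whose convex hull contains $x$. Starting at each of these vertices, walk around $\conv J$ in both directions, and put into $N'$ the first point of $N_J$ encountered, if there is one. The starting vertex counts as encountered.

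Suppose that $x\in H$ lies in $T\setminus T^\circ$. Then $x$ lies in a piece $I\cap h$ of type (ii), and its slab $J$ is not exceptional. So $h$ contains a point of $N_J$, and it also contains one of the vertices chosen for $x$. The vertices of $\conv J$ in $h$ are consecutive along its boundary. Hence $h$ contains a point of $N'\cap J$, and this point lies in $T$.
\end{proof}

The algorithm tries all $2^{|N|}=n^{o(1)}$ subsets $N'\subseteq N$. For each, it solves the linear program for hitting the sets $T^\circ$ of the triangles missed by $N'$, and discards $N'$ if this program is infeasible. Under the new weights, each of these sets contains a piece of type (i) with weight $\Omega(1)$. So $(*)$ rounds the solution at the loss of a constant factor. The algorithm adds $N'$ to the rounded solution and keeps the smallest hitting set found.

For the set $N'$ of Lemma~\ref{lem:guess}, the linear program has value at most $|H|$. The output therefore has size $O(|H|)$. Summing over the small instances, we conclude:

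\begin{theorem}\label{thm:hit}
For every fixed $\gamma>0$, hitting set for points and $\gamma$-fat triangles has a deterministic polynomial-time $O(1)$-approximation algorithm.
\end{theorem}

\section{Concluding Remarks}

The upper bounds in Theorem~\ref{thm:nets}, and Theorem~\ref{thm:cover}, extend at once to regions given as unions of a bounded number of fat triangles. We have not tried to optimize the approximation factors, the running times, or their dependence on $\gamma$.

Our algorithms minimize the number of chosen points or triangles. They replace an element of an optimal solution by a few others, and this step does not respect costs. It would be interesting to obtain constant factors for the weighted problems.

Finally, Ezra's question of which nets can also serve as relative approximations arises again for the primal range space. For constant $\eps$, the worst-case size of weighted relative $(p,\eps)$-approximations for points and fat triangles is $\Omega(\alpha(1/p)/p)$ by Theorem~\ref{thm:nets}, and $O(\log\log(1/p)/p)$ by~\cite{Ezra}. Our nets do not control how many sample points a range contains, and we leave open whether the lower bound can be attained.

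\appendix
\section{The Two Geometric Constructions}

\subsection{Proof of Lemma~\ref{lem:network}}\label{app:network}

\paragraph{The networks.}
For $i,j\ge0$ we define a network $\N(i,j)$ with $i$ layers. Its outputs are divided into an ordered list of $f(i,j)$ \emph{fans}, where $f(i,j)$ is a multiple of $2M$. Each fan has $j$ outputs, with ranks $1,\dots,j$. The network $\N(0,j)$ has $2M$ fans and no switches. The network $\N(i,0)$ has $2M$ empty fans and no wires.

For $i,j\ge1$, put $N=f(i,j-1)$. Take $\N^*=\N(i-1,N)$, and take one copy of $\N(i,j-1)$ for each fan of $\N^*$. Append a layer to $\N^*$ as follows. In each fan, divide the positions $1,\dots,N$ into consecutive groups of $2M$, each forming a gate. For $1\le u\le M$, the $u$th and $(M+u)$th positions of a group enter a switch, the former as its first input. A crossed switch exchanges its two positions.

The wire leaving this layer at position $t$ becomes the output of rank $j$ in the $t$th fan of the corresponding copy. The enlarged fans of the copies, ordered lexicographically, are the fans of $\N(i,j)$. Thus $f(i,j)=Nf(i-1,N)$, and every wire passes through $i$ layers.

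The network of the lemma is $\N(i,1)$. To bound its size, put $g_i(x)=xf(i,x)$, so that $f(i,j)=g_{i-1}^{(j)}(2M)$. For $x\ge2M\ge4$ we have $g_0(x)\le x^2\le A_2(x)$. If $g_{i-1}\le A_k$ in this range, where $k\ge2$, then
\[
g_i(x)\le xA_k^{(x)}(x)\le A_k^{(3x)}(1)=A_{k+1}(3x)\le A_{k+2}(x).
\]
The last step uses $A_{k+2}(x-1)\ge3x$. Hence $n=f(i,1)=g_{i-1}(2M)\le A_{2i}(2M)$.

\paragraph{Drawings.}
The \emph{region under} a non-vertical segment is the closed set of points on or vertically below it. Fix a setting of $\N(i,j)$ and a number $\Lambda>1$. A \emph{$\Lambda$-drawing} assigns a non-vertical segment to each path, a \emph{witness} point to each gate, and an \emph{apex} point to each fan. Witnesses and apexes are called \emph{special points}. We require the following.
\begin{itemize}
\item[(D1)] The segments of the paths ending in a fan have its apex as their left endpoint. Their slopes, in order of rank, satisfy $\sigma_1>\dots>\sigma_j$. The differences $\lambda_t=\sigma_1-\sigma_t$ satisfy $\lambda_{t+1}\ge\Lambda\lambda_t$.
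\item[(D2)] The special points have distinct $x$-coordinates, and the apexes appear from left to right in the order of the fans.
\item[(D3)] If a path is selected at a gate, the witness lies in the interior of the region under its segment. In every other case, apart from an apex and a segment of its own fan, a special point lies outside the region under a segment.
\end{itemize}
These conditions are preserved by translations and by the maps $(x,y)\mapsto(ax,by+cx)$ with $a,b>0$. Condition (D3) is also preserved by small perturbations.

We show by double induction that a $\Lambda$-drawing exists for every setting and every $\Lambda$. When $i=0$ or $j=0$, we draw the fans in disjoint vertical strips. So let $i,j\ge1$.

\smallskip\noindent{\bf (i) The copies.}
Take a $\Lambda$-drawing of each copy of $\N(i,j-1)$, for its own setting, with all $x$-coordinates in $[0,1]$. Let $d>0$ be the smallest horizontal distance between two special points of the same copy. Compress the drawings vertically until all $y$-coordinates and all slopes have absolute value less than $\min\{d,1/\Lambda\}/8$.

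A ray leaving an apex to the right, with slope in $[-2,-1/2]$, now passes strictly below all later special points of the copy. Adding such a slope to a fan, with rank $j$, preserves (D1). If $(x_t,y_t)$ is the $t$th apex of a copy, the numbers $b_t=x_t+y_t$ lie in $[-1,2]$ and satisfy $b_{t+1}-b_t\ge d/2$.

\smallskip\noindent{\bf (ii) The new witnesses.}
Take a $(40/d)$-drawing of $\N^*$. Apply the map $(x,y)\mapsto(x,\delta y-x)$, where $\delta>0$ will be sufficiently small. Consider one of its fans, whose slopes $\sigma_t$ have become $-1+\delta\sigma_t$, together with the corresponding copy. Let $\pi$ be the permutation of positions performed by the new layer in this fan.

Through the apex of the copy with index $\pi(t)$, draw the line $\ell_t$ of slope $-1+\delta\sigma_t$. For fixed $u>0$, its height at $x=u/\delta$ is
\[
(\sigma_1-1/\delta)u+b_{\pi(t)}-\lambda_tu+o(1)\qquad\text{as }\delta\to0,
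\]
where $\lambda_t=\sigma_1-\sigma_t$. Let $c$ be the last position in the first half of a new gate, and put $u=4/\lambda_{c+1}$. Then $\lambda_tu\le d/10$ for $t\le c$, and $\lambda_tu\ge4$ for $t>c$. Place the witness of the gate at
\[
\bigl(\,u/\delta,\ \ (\sigma_1-1/\delta)u+(b_c+b_{c+1})/2\,\bigr).
\]
For small $\delta$, it lies strictly below $\ell_t$ if $t\le c<\pi(t)$, and strictly above $\ell_t$ otherwise. The condition $t\le c<\pi(t)$ says exactly that the path is selected at this gate.

Fix $\delta$ small enough for all fans. We also require that the new witnesses lie to the right of $x=1$, and that all the slopes $-1+\delta\sigma_t$ lie in $[-2,-1/2]$.

\smallskip\noindent{\bf (iii) Assembling the drawing.}
For each fan of $\N^*$, shrink its copy, its new witnesses and its lines $\ell_t$ by a homothety centered at the old apex. Replace each segment of the fan by the part of its line $\ell_t$ that runs from the new apex to the $x$-coordinate of the old right endpoint. Then discard the old apex.

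As the ratio of the homotheties tends to zero, the new segments converge to the old ones. Each copy, with its new witnesses, converges to the old apex. Conditions (D2) and (D3) for $\N^*$ therefore give (D3) for all pairs that involve a witness of $\N^*$, and for all pairs associated with two different fans of $\N^*$. The remaining pairs were treated in (i) and (ii). Conditions (D1) and (D2) hold by construction. This completes the induction.

\paragraph{From segments to triangles.}
Take a drawing of $\N(i,1)$ and compress it vertically. Replace each segment by the equilateral triangle below it that has the segment as a side. Once the slopes are small, this triangle lies in the region under the segment. After sufficient compression it also contains every witness in the interior of that region. By (D3), the witnesses and the triangles have the required incidences. \qed

\subsection{Proof of Proposition~\ref{prop:structure}}\label{app:structure}

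Let $S$ consist of the first points of the given intervals. Put
\[
c=\tfrac12\sin(\gamma/2),\qquad K_0=68/c,\qquad K=\max\{K_0,\,576/\theta\}.
\]
The cells are those of $F_0$ defined by its $8$-marked boxes. By Lemma~\ref{lem:transfer}, each meets $O(1)$ of the given intervals. The slabs of each frame in $\Phi$ are those defined by its $K$-marked boxes. We put all slabs into $\Y$, and add further members below.

Let $T$ be an input triangle of diameter $D$ such that $T\cap X$ is not contained in a cell. Some marked box $R$ of $F_0$ contains some, but not all, of $T\cap X$. Boxes that meet are nested, and $T$ lies in a box of diameter at most $9D$. Hence $\diam R\le9D$. The pair $s,s'\in S$ that marks $R$ therefore satisfies
\[
|s-s'|\le72D\qquad\text{and}\qquad\dist(s,T)\le16|s-s'|.
\]
Let $G$ be the set of points of $S$ within distance $72D$ of $s$, and put $\Delta=\diam G$. Let $s_G$ be an endpoint of a diametral pair of $G$, chosen in a way that depends only on $G$. Since $s,s'\in G$, we have
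\[
0<\Delta\le144D\qquad\text{and}\qquad\dist(s_G,T)\le17\Delta.
\]
We cover the points $y\in T\cap X$ according to their distance $r=|y-s_G|$. Every piece that we use is a subset of $T\cap X$.

\paragraph{Near points: $r\le K_0\Delta$.}
Apply Lemma~\ref{lem:decomp} at $y$ with radius $\theta\Delta/288\le\theta D/2$. Only $O(1)$ boxes arise for all such $y$. Each is $K$-marked by the diametral pair of $G$, so its points form a union of consecutive slabs. An anchored shadow of such a box is the union of a piece of type (ii) and an anchored shadow of one slab.

\paragraph{Far points: $r>K_0\Delta$.}
Here $r\le D+17\Delta\le D+r/2$, so $r\le2D$. The points of $G$ are at distance between $0.9r$ and $1.1r$ from $y$. The points of $S\setminus G$ are at distance more than $72D-1.1r>3r$ from $y$. Thus $0.9r\le\dist(y,S)\le r$, and $y$ belongs to
\[
X_G=\bigl\{\,x\in X:\ |x-s_G|>K_0\diam G,\ \ \dist(x,S\setminus G)>3|x-s_G|\,\bigr\}.
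\]
The sets $X_G$ for different $G$ are disjoint. Indeed, a point $x\in X_G$ determines $G$ as the set of points of $S$ within distance $2\dist(x,S)$ of $x$. We distinguish two cases.

\smallskip\noindent{\bf (a) Two edge lines of $T$ are within distance $cr$ of $y$.}
The angle of $T$ between these edges lies in $[\gamma,\pi-2\gamma]$. So their common vertex $z$ satisfies $|y-z|\le cr/\sin(\gamma/2)=r/2$. In particular, $r$ is within a factor of two of $|z-s_G|$.

Apply Lemma~\ref{lem:decomp} at $y$ with radius $\theta r/4\le\theta D/2$, and add $Q\cap X$ to $\Y$, where $Q$ is the resulting box. Only $O(1)$ boxes arise for each vertex of $T$, and each gives two pieces of type (i).

Every point $x$ of such a box has $r/2\le\dist(x,S)\le2r$. Hence $\diam Q/\dist(x,S)$ lies between $\theta/16$ and $\theta/2$. It follows that a point of $X$ lies in only $O(1)$ distinct boxes of this kind, over all triangles.

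\smallskip\noindent{\bf (b) At most one edge line of $T$ is within distance $cr$ of $y$.}
Let $h$ be the inner halfplane of this edge, or of any edge if there is none. Divide the plane around $s_G$ into $O(1)$ sectors of half-angle at most $\arctan(c/4)$. We use the same directions for all $G$, chosen so that no sector axis is perpendicular to an input edge.

Let $\Sigma$ be the sector containing $y$. Let $(\xi,\zeta)$ be orthonormal coordinates with origin $s_G$ and with the positive $\xi$-axis along the axis of $\Sigma$. We claim that
\begin{equation}\label{eq:piece}
\{\,x\in X_G\cap\Sigma:\ \xi(x)\le\xi(y)\,\}\cap h\ \subseteq\ T.
\end{equation}
Let $e$ be the signed distance from one of the other two edge lines, positive inside $T$. Then $e(y)>cr\ge c\,\xi(y)$ and $e(s_G)\ge-17\Delta$. For $x$ in the left side of~\eqref{eq:piece}, put $\lambda=\xi(x)/\xi(y)\in(0,1]$. Both $x$ and $s_G+\lambda(y-s_G)$ lie in $\Sigma$ and have the same $\xi$-coordinate, so they are within distance $c\,\xi(x)/2$ of each other. Therefore
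\[
e(x)\ \ge\ \lambda e(y)-17\Delta-c\,\xi(x)/2\ \ge\ c\,\xi(x)/2-17\Delta\ >\ 0,
\]
where the last step uses $\xi(x)\ge|x-s_G|/2>K_0\Delta/2$. This proves~\eqref{eq:piece}.

For fixed $\Sigma$ and $h$, the sets in~\eqref{eq:piece} are nested. So $O(1)$ of them cover all the points $y$ of case (b).

It remains to express these sets as anchored shadows. Add $X_G\cap\Sigma$ to $\Y$ twice, with the coordinates $(\xi,\eta)$ given by $\eta=\pm\zeta+B\xi$, and with the lexicographic order in each case. These are sweeps, and the condition $\xi(x)\le\xi(y)$ defines a prefix. If $B$ is sufficiently large in terms of the slopes of the input edges, the inner halfplane of every input edge is a lower halfplane for one of the two signs. Hence the sets in~\eqref{eq:piece} are pieces of type (i). Since the sets $X_G\cap\Sigma$ are pairwise disjoint, these new members of $\Y$ cover each point at most twice.

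All the marked boxes, the sets $G$, and the pieces can be listed in polynomial time. This completes the proof. \qed

\end{document}
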